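# Pointwise equidistribution on expanding submanifolds of homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shi proved that almost every point on an orbit of an abelian expanding subgroup is Birkhoff generic for a diagonalizable flow. We prove this for every smooth expanding submanifold, with no restriction on the flow, the ambient Lie group, the lattice or the base point. The conclusion also holds along every separated sequence of times. For analytic submanifolds the expansion hypothesis is necessary. This answers four problems of Solan and Wieser.

## 1. Introduction

Let $G$ be a connected semisimple Lie group and $(a_t)$ a one-parameter subgroup that is Ad-diagonalizable over $\mathbb R$. Representations are finite dimensional. In a representation, $\pi_+$ is the $a_t$-equivariant projection onto the sum of the expanded eigenspaces.

Let $G\to L$ be a homomorphism of Lie groups, $\Gamma<L$ a lattice, and $x\in L/\Gamma$. If $G$ has no compact factors, then $\overline{Gx}$ carries a homogeneous probability measure $\mu_{\overline{Gx}}$ [R]. We ask when almost every point of a submanifold of $Gx$ is Birkhoff generic for this measure.

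### Previous results

- Shi [Shi] proved this for orbits of the unstable horospherical subgroup $G^+$, when $a_1$ is nontrivial in each simple factor. He also proved it for abelian expanding subgroups $U\le G^+$ normalized by $(a_t)$. *Expanding* means that $\pi_+(Uv)\ne0$ for each nonzero $v$ in each nontrivial irreducible representation. He left open nonabelian $U$ and curves.
- Prohaska, Sert and Shi [PSS] removed the abelian hypothesis and treated certain self-affine measures on $U$.
- Solan and Wieser [SW] treated nondegenerate analytic curves when $G=L=\mathrm{SL}_d(\mathbb R)$, $\Gamma=\mathrm{SL}_d(\mathbb Z)$, and $a_t$ has two eigenvalues. Their open problems include the extensions to nonabelian horospheres, to smooth curves, to general $L/\Gamma$, and to sequences of times.

Complementary results concern spaces of affine lattices [FSU, Z], error rates for horospherical measures [KSW], and degenerate affine subspaces under Diophantine conditions [SY2]. Equidistribution of translated curves on average over the parameter is proved in [Sh2, Y, SY1]. We do not address rates, degenerate submanifolds or fractal measures.

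### New results

A smooth function is *flat* at a point if its Taylor series there is zero.

**Definition.** Let $\Omega\subset\mathbb R^d$ be nonempty and open. A $C^\infty$ map $\varphi:\Omega\to G$ is *expanding at $s_0$* if, for every nontrivial irreducible representation $V$ of $G$ and every nonzero $v\in V$, the function $s\mapsto\pi_+(\varphi(s)v)$ is not flat at $s_0$.

This forces $G$ to have no compact factors. For analytic $\varphi$ and connected $\Omega$, it is exactly Shi's condition with $\varphi(\Omega)$ in place of $U$.

**Theorem 1.** *Suppose $\varphi$ is expanding at almost every point. Let $G\to L$, $\Gamma$ and $x$ be arbitrary, and let $(t_n)$ satisfy $\inf_n(t_{n+1}-t_n)>0$. Then for almost every $s\in\Omega$ and all $f\in C_c(L/\Gamma)$,*
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N f(a_{t_n}\varphi(s)x)=\lim_{T\to\infty}\frac1T\int_0^Tf(a_t\varphi(s)x)\,dt=\int f\,d\mu_{\overline{Gx}}.$$

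**Theorem 2.** *Suppose $\varphi$ is analytic, $\Omega$ is connected, and $\varphi$ is not expanding. Then there are $G\to L$, $\Gamma$ and $x$ for which no point $\varphi(s)x$ is Birkhoff generic for $\mu_{\overline{Gx}}$.*

**Proposition 3.** *The following maps are expanding.*

(a) *Analytic charts of any connected expanding subgroup.*

(b) *The curves in the main theorem of [SW].*

(c) *The map $s\mapsto u(F(s))\in\mathrm{SL}_{m+1}(\mathbb R)$, where $u(y)=\begin{pmatrix}1&y\\0&I_m\end{pmatrix}$, at every point where the smooth map $F:\Omega\to\mathbb R^m$ is nondegenerate, meaning that its derivatives of positive order span $\mathbb R^m$. Here $a_t=\mathrm{diag}(e^t,e^{-r_1t},\dots,e^{-r_mt})$, with arbitrary weights $r_i>0$ of sum $1$.*

Thus Theorem 1 contains the main theorems of [Shi] and [SW], and answers the four problems above. Applying it to (c) gives the following corollary, because the relevant set of lattices has null boundary.

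**Corollary 4.** *Let $F$ be smooth and nondegenerate almost everywhere, let $(t_n)$ and $(r_i)$ be as above, and let $c>0$. For almost every $s$, the set of $n$ for which*
$$|p+q\cdot F(s)|\le ce^{-t_n},\qquad |q_i|\le ce^{r_it_n}\quad(1\le i\le m)$$
*has a nonzero integer solution has a density. This density is the Haar measure of the set of unimodular lattices with a nonzero point in $[-c,c]^{m+1}$.*

### Method

We follow the average of $f(a_t\varphi(\cdot)x)$ over the dyadic interval of length $2^{-j}$ containing $s$, as $j$ grows. For most times, this average changes only near finitely many *resonant* levels $j=\lambda_it$. Since these levels move with $t$, the changes are almost orthogonal and cancel.

The main new step concerns the other levels. There, one element of $G$ makes every linearized trajectory that is bounded on an interval bounded on a much longer interval (Lemma 10). A packing argument then shows that changes are rare. No Margulis function is needed.

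Almost orthogonality and martingales were used for this problem in [CE, Shi, SW], and [SW] also discards exceptional intervals by Borel–Cantelli. Taylor approximation on shrinking intervals is used in [SY1]. Kempf's theory was applied to translates of curves in [Y].

## 2. Preliminaries

### 2.1 Reductions

It suffices to prove the discrete statement for one $f$. Indeed, $C_c$ is separable, and the continuous statement follows by taking $t_n=n$ and the function $\int_0^1f\circ a_u\,du$.

By complete reducibility, expansion at $s_0$ says that in any representation only $G$-fixed vectors make $\pi_+(\varphi v)$ flat at $s_0$. This property passes to local lifts of $\varphi$ to the universal cover. To see this, let $V$ be a complex irreducible representation of the cover, of dimension $z$. The centre acts trivially on $V^{\otimes z}$. If $\pi_+(\varphi v)$ is flat, so is $\pi_+(\varphi v^{\otimes z})$. Hence $v^{\otimes z}$ is fixed, and so is $v$.

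Replace $L/\Gamma$ by $\overline{Gx}$ and pass to universal covers. We may then assume that $L$ is connected and simply connected, $x=\Gamma$, and $Gx$ is dense in $X=L/\Gamma$. We may also replace $\Gamma$ by a finite index subgroup: the new orbit closure is homogeneous of full dimension, so the orbit is still dense.

By Ado's theorem there is a homomorphism $L\to\mathrm{SL}(E)$ with injective differential. We regard $\mathfrak l=\operatorname{Lie}L$ as a subalgebra of $\mathfrak{sl}(E)$.

### 2.2 Polynomial maps

Fix a basis $Y_1,\dots,Y_r$ of $\mathfrak g$ consisting of ad-nilpotent elements. A *polynomial map of degree at most $k$* is a map
$$\theta(s)=g\exp(P_1(s)Y_1)\cdots\exp(P_r(s)Y_r)\,g'\qquad(s\in\mathbb R),$$
with $g,g'\in L$ and $\deg P_i\le k$. In a fixed representation its entries are polynomials of bounded degree.

Write $\|P\|_Q=\sup_Q\|P\|$ and $\operatorname{osc}_QP=\operatorname{diam}P(Q)$. Positive constants $C,c,\alpha$ may change from line to line. For nonzero vector polynomials of bounded degree and intervals $Q\subset Q'$, we use these standard estimates.

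- **(P1)** $|\{s\in Q:\|P(s)\|\le\eta\|P\|_Q\}|\ll\eta^\alpha|Q|$.
- **(P2)** $\operatorname{osc}_QP\ll(|Q|/|Q'|)\,\|P\|_{Q'}$.
- **(P3)** $\|P\|_{Q'}\ll(|Q'|/|Q|)^C\|P\|_Q$, and likewise for $\operatorname{osc}$.

### 2.3 The cusp

**Lemma 5.** *After passing to a finite index subgroup of $\Gamma$, there is a $\Gamma$-invariant set $\Sigma_\infty$ in a representation of $L$ such that*
$$\delta(g)=\min\Big(1,\inf_{v\in\Sigma_\infty}\|gv\|\Big),\qquad \delta(\theta,Q)=\min\Big(1,\inf_{v\in\Sigma_\infty}\|\theta v\|_Q\Big)$$
*have the following properties.*

- **(C1)** *$\delta$ is positive and continuous on $X$, and the sets $\{\delta\ge\eta\}$, $\eta>0$, are compact.*
- **(C2)** *For polynomial $\theta$ of bounded degree, $|\{s\in Q:\delta(\theta(s))<\eta\}|\ll\eta^\alpha\,\delta(\theta,Q)^{-C}|Q|$.*
- **(C3)** *For $R\ge1$, $\#\{v\in\Sigma_\infty:\|gv\|\le R\}\ll(R/\delta(g))^C$.*

*Proof.* As in [Shi, §4.1], [BQ, Lemma 6.1] gives a proper equivariant map $X\to\prod L_i/\Gamma_i$. Here the $\Gamma_i$ are irreducible lattices in adjoint semisimple groups without compact factors. We construct a set for each noncompact $L_i/\Gamma_i$ and take the union.

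In higher rank, Margulis arithmeticity gives a proper equivariant map to some $\mathrm{SL}_N(\mathbb R)/\mathrm{SL}_N(\mathbb Z)$. Take the nonzero decomposable vectors of $\bigwedge^j\mathbb Z^N$, $0<j<N$. Then (C1) is Mahler's criterion. Property (C2) is [KM, Theorem 5.2] combined with Minkowski's theorem. Property (C3) holds because nonzero vectors of $\bigwedge^jg\mathbb Z^N$ have length $\gg\delta(g)^j$.

In rank one, take the $\Gamma_i$-orbits of volume vectors of the Lie algebras of the horospherical subgroups representing the cusps. By [GR], (C1) holds, and for some $c_0>0$ each $g$ admits at most one such $v$, up to sign, with $\|gv\|<c_0$.

Put $\rho=\min(c_0,\delta(\theta,Q))$. The components of the sets $\{s\in Q:\|\theta(s)v\|<\rho\}$ are disjoint, and on each one the supremum of $\|\theta v\|$ is $\rho$. So (P1) gives (C2).

Finally, each $gv$ is contracted at a fixed exponential rate by a one-parameter subgroup from a compact family. So if $\|gv\|\le R$, then $\|g'gv\|<c_0$ for some $g'$ in a fixed $1$-net of a ball of radius $O(\log 2R)$ in $L_i$. The net has $O(R^C)$ points, and each accounts for at most two vectors. This gives (C3). ∎

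### 2.4 Unipotent dynamics

Let $\mathcal H$ be the family of closed connected subgroups $H\le L$, including the trivial group, with two properties: $H\cap\Gamma$ is a lattice in $H$, and the Ad-unipotent one-parameter subgroups of $L$ lying in $H$ generate a group acting ergodically on $H\Gamma/\Gamma$.

Let $\mu_H$ be the invariant probability measure on this closed orbit. Choose $0\ne p_H\in\bigwedge^{\dim H}\mathfrak h$, and let $N_H$ be its stabilizer in $L$. Then $H$ is normal in $N_H$.

For $W$ generated by Ad-unipotent one-parameter subgroups, put
$$N(H,W)=\{g:W\subset gHg^{-1}\},\qquad S(H,W)=\bigcup_{H'\in\mathcal H,\ H'\subsetneq H}N(H',W).$$
We use the following results.

- **(U1)** $\mathcal H$ is countable [R], and $\Gamma p_H$ is closed and discrete [DM, Theorem 3.4]. In particular $N_H\Gamma$ is closed.
- **(U2)** The sets $N(H,W)$ cover $L$. For a $W$-invariant probability measure, the ergodic component at almost every point $g\Gamma$ with $g\in N(H,W)\setminus S(H,W)$ is $g\mu_H$. See [R] and [MS, §2].
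- **(U3)** [Sh1, Theorem 4.1] Fix $\eta>0$, a degree bound, and a compact set $K_0\subset(N(H,W)\setminus S(H,W))\Gamma/\Gamma$. There is a compact set $\Phi_0\subset\bigwedge^{\dim H}\mathfrak l$ such that $gp_H\in\Phi_0$ implies $g\in N(H,W)$, with the following property. For each neighbourhood $\Phi$ of $\Phi_0$ there is an open $\Psi\supset K_0$ such that, for every polynomial $\theta$ and bounded open interval $Q$, either $\theta(Q)\gamma p_H\subset\Phi$ for some $\gamma\in\Gamma$, or $|\{s\in Q:\theta(s)\Gamma\in\Psi\}|\le\eta|Q|$.

### 2.5 One representation for all subgroups

The vector $p_H$ does not detect motion inside $N_H/H$. We need a single representation that detects this motion for every $H$.

Let $\mathbf S_H$ be the identity component of the stabilizer of $p_H$ in $\mathrm{SL}(E_{\mathbb C})$. Let $\mathfrak u_H$ be the span of the nilpotent matrices in $\mathfrak h$. Its complexification is an ideal of $\operatorname{Lie}\mathbf S_H$.

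**Lemma 6.** *There is a rational representation $V_0$ of $\mathrm{SL}(E_{\mathbb C})$ containing, for each $H\in\mathcal H$, an $\mathbf S_H$-invariant subspace $V_H$ on which $\mathbf S_H$ acts with determinant $1$ and $\operatorname{Lie}\mathbf S_H$ acts with kernel $\mathfrak u_H\otimes\mathbb C$.*

*Proof.* Consider all pairs $(p,\mathfrak u)$, where $p\in\bigwedge\mathfrak{sl}(E_{\mathbb C})$ and $\mathfrak u$ is an ideal of the annihilator of $p$ that is spanned by nilpotent matrices. These pairs form a constructible set.

For such a pair, let $\mathbf S$ be the connected stabilizer of $p$. Then $\mathfrak u$ is the Lie algebra of a closed normal subgroup $\mathbf U$, and $\mathbf S/\mathbf U$ embeds in some $\mathrm{SL}(V_1)$. The connected stabilizer of a vector is observable: each of its rational representations is a subrepresentation of a representation of the ambient group [BHM]. So each pair has a suitable subspace in some representation.

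Choose representations $V^{(1)}\subset V^{(2)}\subset\cdots$ such that every representation embeds in one of them. The requirements can be stated in terms of the Lie algebra, so by Chevalley's theorem the pairs for which $V^{(i)}$ works form a constructible set. An increasing sequence of constructible sets exhausting a constructible set over $\mathbb C$ is eventually equal to it. Hence one $V^{(i)}$ works for all pairs. ∎

From now on, $V$ is the real representation of $L$ obtained by adding $V_0$, $\bigwedge\mathfrak l$, and the representation of Lemma 5. Write $V=V^G\oplus V'$ as a $G$-module, and $v=v^G+v'$ accordingly.

Let $q_H$ be the tuple consisting of $p_H$ and a real basis of $V_H$. The stabilizer of $q_H$ in $L$ has Lie algebra $\mathfrak u_H$, so its identity component lies in $H$.

### 2.6 Reduction to curves

We will prove Theorem 1 for curves $\varphi$ that are smooth near $[0,1]$ and satisfy, for some $l\ge1$,
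$$\max_{0\le i\le l}\Big\|\frac{d^i}{ds^i}\pi_+(\varphi(s)v)\Big\|\gg\|v'\|\qquad(s\in[0,1],\ v\in V).\tag{1}$$

This suffices. Suppose the original map is expanding at $s_0$. Since $V'$ is finite dimensional, there is $l_0$ such that $\pi_+(\varphi v)$ has a nonzero Taylor coefficient of order at most $l_0$ for each nonzero $v\in V'$.

Put $\sigma(r)=(r^{n_1},\dots,r^{n_d})$, where $n_i=A+(l_0+1)^i$ and $A>l_0(l_0+1)^d$ is an integer. Under $\sigma$, the monomials of degree at most $l_0$ become distinct powers of $r$. Their exponents are smaller than those coming from monomials of higher degree.

So $r\mapsto\varphi(s_0+\sigma(r))$ satisfies the inequality in (1) at $r=0$. By continuity, $r\mapsto\varphi(s+\sigma(r))$ satisfies it on a fixed small interval for all $s$ near $s_0$. Apply the curve case to these curves. By Fubini's theorem, the conclusion holds almost everywhere near $s_0$.

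## 3. Limits of polynomial pieces

Let $B=[0,1]$. In this section the $\theta_n$ are polynomial maps of bounded degree.

**Lemma 7.** *Let $q$ be a vector in a representation of $L$, with stabilizer $N$. Suppose $\theta_n(r_n)\to1$ for some $r_n\in B$, and $\theta_nq\to q$ uniformly on $B$. Then for large $n$ we have $\theta_n=c_nh_n$, with $h_n:B\to N^\circ$ smooth and $c_n\to1$ in $C^1(B)$.*

*Proof.* The orbit map on $L/N$ is an injective immersion. If $O$ is a relatively compact open neighbourhood of the base point, the image of $\partial O$ is compact and misses $q$. Since $B$ is connected, $\theta_n(B)N\subset O$ for large $n$.

The polynomials $\theta_nq$ converge in $C^1$, so $\theta_nN$ converges in $C^1$ to the base point. Define $c_n$ using a smooth local section of $L\to L/N$. ∎

**Proposition 8.** *Let $Q_n$ be intervals and $s_n\in Q_n$, with $\theta_n(s_n)\to g$. Suppose that for all $H\in\mathcal H$ and $q\in\{p_H,q_H\}$, the sequence $\operatorname{osc}_{Q_n}(\theta_nq)$ tends to $0$ or to $\infty$.*

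*Then there is a smallest $M\in\mathcal H$ with $\operatorname{osc}_{Q_n}(\theta_nq_M)\to0$. The images in $X$ of normalized Lebesgue measure on $Q_n$ converge to $g\mu_M$.*

*Proof.* We may assume $Q_n=B$ and $g=1$. Call $H$ *stable* if $\theta_np_H\to p_H$ uniformly, and *frozen* if $\theta_nq_H\to q_H$ uniformly.

By (C1) and (C2), the images of Lebesgue measure under $r\mapsto(r,\theta_n(r)\Gamma)$ are tight. Let $\nu=\int_B\delta_r\otimes\nu_r\,dr$ be any subsequential limit. By Lemma 7, for almost every $r$ the measure $\nu_r$ is carried by $N_H\Gamma/\Gamma$ for every stable $H$, and by $H\Gamma/\Gamma$ for every frozen $H$.

**Step 1.** *Let $H$ be stable but not frozen. For almost every $r$, if $\nu_r$ is $H$-invariant, then it is invariant under $\exp(\mathbb RY)$ for some nilpotent matrix $Y\in\mathfrak l\setminus\mathfrak h$.*

Put $N=N_H$, and write $\theta_n=c_nh_n$ by Lemma 7. Let $\bar h_n=h_n|_{V_H}$, and fix a linear projection $\mathrm{pr}:V\to V_H$. The matrix
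$$A_n=\mathrm{pr}\circ\theta_n|_{V_H}$$
is polynomial of bounded degree. It equals $\epsilon_n\bar h_n$, where $\epsilon_n=\mathrm{pr}\circ c_n|_{V_H}\to1$ in $C^1$. Thus $\det A_n\to1$ uniformly and $A_n(s_n)\to1$. Since $H$ is not frozen, $\|A_n\|_B\to\infty$.

By Gronwall's inequality, $T_n=\|A_n'\operatorname{adj}A_n\|_B\to\infty$. Along a subsequence, $T_n^{-1}A_n'\operatorname{adj}A_n$ converges to a nonzero polynomial $Y(r)$. Consequently
$$T_n^{-1}A_n'A_n^{-1}\to Y,\qquad T_n^{-1}\bar h_n'\bar h_n^{-1}\to Y$$
uniformly. In particular $Y(r)$ lies in $\mathfrak n/\mathfrak u_H\subset\operatorname{End}V_H$.

For interior $r$, the polynomials $\xi\mapsto A_n(r+\xi/T_n)A_n(r)^{-1}$ converge to $\exp(\xi Y(r))$. Hence $Y(r)$ is nilpotent on $V_H$.

Lift $Y(r)$ to $\mathfrak n$ and take its Jordan decomposition in $\mathfrak{sl}(E)$. The semisimple part lies in $\operatorname{Lie}\mathbf S_H$ and kills $V_H$, so it lies in $\mathfrak u_H$. Therefore $Y(r)$ has a nilpotent lift in $\mathfrak n$. When $Y(r)\ne0$, this lift is outside $\mathfrak u_H$, hence outside $\mathfrak h$.

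It remains to prove invariance. Let $\bar X=N/H(\Gamma\cap N)$. This is a manifold on which $H$ acts trivially. Let $\bar\nu_r$ be the image of $\nu_r$ in $\bar X$. For $\phi\in C_c^\infty(0,1)$ and $F\in C_c^\infty(\bar X)$,
$$0=T_n^{-1}\int_B\frac{d}{dr}\big[\phi(r)F(h_n(r))\big]\,dr\longrightarrow\int_B\phi(r)\int_{\bar X}Y(r)F\,d\bar\nu_r\,dr.$$
So $\bar\nu_r$ is $\exp(\mathbb RY(r))$-invariant for almost every $r$. An $H$-invariant probability measure on $N/(\Gamma\cap N)$ is determined by its image in $\bar X$. Since $N$ normalizes $H$, Step 1 follows.

**Step 2.** *For almost every $r$ the following holds. If $\nu_r$ is invariant under a group $W$ generated by Ad-unipotent one-parameter subgroups, then it is invariant under a stable group containing $W$.*

Let $r$ be a Lebesgue point of $r\mapsto\nu_r$. Choose $H$ of minimal dimension such that $\nu_r$ charges $N(H,W)\Gamma/\Gamma$. Then $S(H,W)\Gamma/\Gamma$ is $\nu_r$-null. Apply (U3) to $K_0$ and $\eta$ with $\nu_r(K_0)>\eta$. Take $\Phi$ bounded, with $\overline\Phi\cap\Gamma p_H\subset\Phi_0$.

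For a small fixed interval $Q\ni r$, the second alternative of (U3) fails for large $n$. Hence $\theta_n(Q)\gamma_np_H\subset\Phi$ for some $\gamma_n\in\Gamma$. By (P3), $\theta_n\gamma_np_H$ is bounded on $B$. Evaluating at $s_n$ and using (U1), we find that $\gamma_np_H$ equals a fixed $\gamma p_H$ along a subsequence.

The hypothesis now shows that $\gamma H\gamma^{-1}$ is stable. It follows that $\gamma p_H\in\overline\Phi$, so $W\subset\gamma H\gamma^{-1}$. Replace $H$ by this conjugate.

Now $\nu_r$ is carried by $N_H\Gamma/\Gamma$, and $N_H\subset N(H,W)$. By (U2), almost all ergodic components of $\nu_r$ have the form $h\mu_H$ with $h\in N_H$. They are therefore $H$-invariant.

**Step 3.** Fix a typical $r$. Among the stable groups preserving $\nu_r$, choose $M$ with $\dim\mathfrak u_M$ maximal. The trivial group is a candidate.

If $M$ were not frozen, Step 1 would give a nilpotent $Y\notin\mathfrak u_M$. Step 2, applied to the group generated by $\exp\mathfrak u_M$ and $\exp(\mathbb RY)$, would contradict maximality.

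So $M$ is frozen, and $\nu_r=\mu_M$. For any frozen $H$, this measure is carried by $H\Gamma/\Gamma$, so $M\subset H$. Thus $M$ is the smallest frozen group, and it depends on neither $r$ nor the subsequence. ∎

## 4. Contraction at nonresonant scales

If $G$ acts trivially on $V$, then $X$ is a point. Otherwise, write the eigenvalues of $a_t$ on $V$ as $2^{\chi t}$, and call the numbers $\chi$ *weights*. Let $\chi_0$ be the least positive weight, and put
$$\kappa=\max|\chi|,\qquad\varepsilon=\chi_0/(4l).$$
Fix an integer $k$ with $k\varepsilon\ge2\kappa+1$. The *resonances*
$$\varepsilon=\lambda_0<\lambda_1<\dots<\lambda_m=2\kappa+1$$
are these two endpoints together with all numbers between them of the form $(\chi-\chi')/d$, where $\chi,\chi'$ are weights and $d\in\{1,\dots,k\}$.

Let $\mathcal P$ be the space of $V$-valued polynomials of degree at most $k$, with a fixed norm. Let $J(s)\subset\mathcal P$ consist of the Taylor polynomials of the maps $r\mapsto\varphi(s+r)v$, for $v\in V$. It has dimension $\dim V$ and depends smoothly on $s$. Put
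$$(\Delta_{t,j}P)(r)=a_tP(2^{-j}r).$$
The Taylor polynomial $P$ of $r\mapsto a_t\varphi(s+2^{-j}r)v$ lies in $\Delta_{t,j}J(s)$. By the choice of $k$, for large $t$,
$$a_t\varphi(s+2^{-j}r)v=P(r)+O(2^{-t}\|P(0)\|)\qquad\text{when }2^{-j}|r|\le2^{-\varepsilon t}.\tag{2}$$

**Lemma 9.** *The interval $[0,1]$ is a countable union of compact sets $K$ with the following property. There are $C,c>0$ and, for $s\in K$ and $1\le i\le m$, subspaces $J_i(s)\subset\mathcal P$ and elements $Z_i(s)\in\mathfrak g$ with $\|Z_i(s)\|\le C$, such that:*

(i) *$J_i$ is Lipschitz on $K$. If $0<\omega\le t$ and $\lambda_{i-1}t+\omega\le j\le\lambda_it-\omega$, then in the Grassmannian*
$$\operatorname{dist}(\Delta_{t,j}J(s),J_i(s))\le C2^{-c\omega}.$$

(ii) *For $\tau\ge0$, for $P\in J_i(s)$, and for $y$ in the span of the values of the elements of $J_i(s)$,*
$$\|e^{\tau Z_i(s)}P(2^\tau\,\cdot)\|\le C\|P\|,\qquad\|e^{\tau Z_i(s)}y\|\le C\|y\|.$$

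*Proof.* On monomials of degree $d$ and weight $\chi$, the operator $\Delta_{t,j}$ has eigenvalue $2^{\chi t-dj}$. In the range of (i), the order of these eigenvalues depends only on $i$, and consecutive ones have ratio at least $2^{c\omega}$.

List the eigenspaces as $\mathcal P_1,\mathcal P_2,\dots$ by decreasing eigenvalue, with projections $\mathrm{pr}_b$. Define the space of leading terms
$$J_i(s)=\bigoplus_b\mathrm{pr}_b\big(J(s)\cap\mathcal P_{\ge b}\big).$$
Partition $[0,1]$ according to the dimensions of all these intersections. The parts are locally closed, hence $\sigma$-compact. On a compact subset of one part, the intersections are kernels of smoothly varying matrices of constant rank. Gaussian elimination then gives (i), with uniform constants.

Now fix $s$ and $i$. The space $J_i(s)$ has a basis $r^{d_b}v_b$, $1\le b\le\dim V$. Put $\mathbf P(r)=(r^{d_b}v_b)_b$.

Take $j=\lambda t$ with $\lambda_{i-1}<\lambda<\lambda_i$. By (i) and (2), there are tuples $\mathbf v_t$ such that
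$$\mathbf P(r)=\lim_{t\to\infty}a_t\varphi(s+2^{-\lambda t}r)\mathbf v_t\qquad\text{for all }r.$$
Hence every $G$-invariant polynomial on tuples takes the same value at $\mathbf P(1)$ and $\mathbf P(0)$.

Let $\mathbf G$ be the Zariski closure of the image of $G$. Let $S$ be the invariant subspace of complex tuples whose entries with $d_b>0$ vanish. Then $\mathbf P(0)\in S$. Invariant polynomials separate disjoint closed invariant sets, so $\overline{\mathbf G\mathbf P(1)}$ meets $S$.

We now use Kempf's theorem [K, Corollary 4.3]: for a connected reductive group over a perfect field, if the orbit closure of a rational point meets a closed invariant subvariety defined over that field, then some rational cocharacter carries the point to a limit in that subvariety.

It gives $Z\in\mathfrak g$, diagonalizable on $V$, such that each $v_b$ involves only nonpositive eigenvalues of $Z$, and only negative ones when $d_b>0$. A large positive multiple of $Z$ satisfies (ii) for some $C$.

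For fixed $C$, the set of $s$ admitting such elements of norm at most $C$ is closed in the compact set under consideration, because $J_i$ is continuous there. Letting $C$ run through the integers finishes the proof. ∎

### The pieces

Fix one set $K$ from Lemma 9. It suffices to prove Theorem 1 for almost every $s\in K$. For large $n$, put
$$t=t_n,\qquad\tau_1=\lceil(\log n)^2\rceil,\qquad\tau_2=\lceil(\log n)^3\rceil,\qquad\omega=\lceil(\log n)^4\rceil.$$
Since $t_n\gg n$, we have $\omega=o(t)$. The $i$-th *range* is
$$\mathbb Z\cap[\lambda_{i-1}t+\omega,\ \lambda_it-\omega]=\{j_i^-,\dots,j_i^+\}.$$

A dyadic interval has *level* $j$ if its length is $2^{-j}$. Write $Q_j(s)$ for the one containing $s$. A *top interval* is a dyadic interval of level $\lceil\varepsilon t\rceil$ that meets $K$.

In each top interval choose $s_0\in K$. Write $\varphi(s)\varphi(s_0)^{-1}$ in the coordinates $\prod\exp(x_iY_i)$, and replace the coordinates by their Taylor polynomials of degree $k$. This gives a polynomial approximation $\psi$ to $\varphi$. On this top interval put
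$$\theta_n=a_t\psi,\qquad D_{n,i}^\tau=\exp(\tau Z_i(s_0)).$$
These functions are defined piecewise on the union of the top intervals. We have $\|(D_{n,i}^\tau)^{\pm1}\|\le2^{C\tau}$, and in $L$,
$$a_t\varphi(s)=\exp(O(2^{-t}))\,\theta_n(s).\tag{3}$$
Since $\lambda_m=2\kappa+1$, it follows that
$$\theta_n(s')=\exp(O(2^{-t/2}))\,\theta_n(s)\qquad(s'\in Q_{j_m^+}(s)).\tag{4}$$

Let $Q$ have level $j\le2\varepsilon t$ and lie in a top interval. By (1) and Taylor's theorem, $\|\pi_+(\varphi v)\|_Q\gg2^{-lj}\|v'\|$. Therefore
$$\|\theta_nv\|_Q\gg\|v^G\|+2^{\chi_0t/2}\|v'\|.\tag{5}$$

**Lemma 10.** *Let $Q$ be a dyadic interval meeting $K$, with level $j$ in the $i$-th range. Let $\tau\in\{\tau_1,\tau_2\}$ and $D=D_{n,i}^\tau$. Let $\widehat Q\supset Q$ be the dyadic interval of level $j-\tau$. Then, uniformly for large $n$:*

(a) *$\|D\theta_nv\|_{\widehat Q}\ll\|\theta_nv\|_Q$ for all $v\in V$.*

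(b) *If $y=\theta_n(s_1)v_1-\theta_n(s_2)v_2$ with $s_1,s_2\in Q$, then*
$$\|Dy\|\ll\|y\|+o(1)\big(\|\theta_nv_1\|_Q+\|\theta_nv_2\|_Q\big).$$

*Proof.* Choose $s\in Q\cap K$, and let $P$ be as in (2). By (2) and (3), $\|P\|\asymp\|\theta_nv\|_Q$. Since $|s-s_0|\le2^{-\varepsilon t}$, Lemma 9(i) gives $P_0\in J_i(s_0)$ with $\|P-P_0\|\ll2^{-c\omega}\|P\|$.

On $\widehat Q$ we have $|r|\le2^\tau$, and so
$$\theta_n(s+2^{-j}r)v=P_0(r)+O(2^{C\tau-c\omega})\|\theta_nv\|_Q.$$
Since $\tau=o(\omega)$, the error is still $o(\|\theta_nv\|_Q)$ after applying $D$. The two inequalities of Lemma 9(ii) give (a) and (b), respectively. ∎

## 5. Almost sure estimates

**Lemma 11.** *Fix $1\le i<m$. Let $\xi_n$ be uniformly bounded functions on $[0,1]$. Suppose $\xi_n$ is constant on intervals of level $j_{i+1}^-$ and has mean zero on intervals of level $j_i^+$. Then $\frac1N\sum_{n\le N}\xi_n\to0$ almost everywhere.*

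*Proof.* Both levels equal $\lambda_it_n+O((\log n)^4)$, and $(t_n)$ is separated. So $\xi_n$ and $\xi_{n'}$ are orthogonal whenever $n,n'\le N$ and $|n-n'|\ge C(\log N)^4$. The average therefore has second moment $O((\log N)^4/N)$. This is summable along the squares, and boundedness handles the remaining $N$. ∎

When applying this lemma, we extend functions by zero outside the top intervals.

Let $b$ be a $G$-valued function that is constant on each top interval. An *$R$-jump for $(b,v)$ in range $i$* is a dyadic interval $Q$ meeting $K$, with level in that range, such that
$$\|b\theta_nv\|_Q\le R,\qquad\operatorname{osc}_Q(b\theta_nv)\ge1/R.$$

**Lemma 12.** *Let $\Sigma\subset V$ be countable, $\|b^{-1}\|\le\beta$, $\tau\in\{\tau_1,\tau_2\}$, and $0<\eta\le1$. Consider the points $s\in K$ that satisfy $\delta(D_{n,i}^\tau\theta_n(s))\ge\eta$ and lie in an $R$-jump for $(b,v)$ in range $i$, for some $v\in\Sigma$. They form a set of measure*
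$$\ll(R^22^{-\tau})^\alpha\sup_{\delta(g)\ge c\eta^C}\#\{v\in\Sigma:\|gv\|\le CR\beta\}.$$

*Proof.* Write $D=D_{n,i}^\tau$. For each $v$, take its jumps $Q$ that contain such a point. Let $\mathcal Q_v$ consist of the maximal intervals among the corresponding $\widehat Q$. These intervals are disjoint.

Let $Q'\in\mathcal Q_v$. By (P2), $\|b\theta_nv\|_{Q'}\gg2^\tau/R$. By (P1), all the jumps of $v$ together occupy measure $\ll(R^22^{-\tau})^\alpha|Q'|$ in $Q'$.

By Lemma 10(a), $\|D\theta_nv\|\le CR\beta$ throughout $Q'$. Also $\delta(D\theta_n,Q')\ge\eta$. So by (C2), $\delta(D\theta_n)\ge c\eta^C$ on at least half of $Q'$.

Integrating over these halves shows that $\sum_v\sum_{Q'\in\mathcal Q_v}|Q'|$ is at most twice the stated supremum. ∎

**Proposition 13.** *Let $b_n=1$ for all $n$, or let $b_n=D_{n,i_0}^{\tau_1}$ for a fixed $i_0$. For each $\zeta>0$ there is $\eta>0$ such that, for almost every $s\in K$, the set*
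$$\{n:\delta(b_n\theta_n(s))<\eta\}$$
*has upper density at most $\zeta$.*

*Proof.* Put $\delta_n(j)=\delta(b_n\theta_n,Q_j(s))$. By (5) and $\tau_1=o(t)$, there is $\eta_0>0$ with $\delta_n(j_1^-)\ge\eta_0$ for large $n$.

*Within a range.* In the same way, $\delta(D_{n,i}^{\tau_2}\theta_n,Q)\gg1$ on each top interval $Q$. By (C2) and Borel–Cantelli, almost surely
$$\delta(D_{n,i}^{\tau_2}\theta_n(s))\ge2^{-\tau_1}\qquad\text{for large }n.$$
Apply Lemma 12 with $\Sigma=\Sigma_\infty$, $b=b_n$, $\tau=\tau_2$ and $\eta=2^{-\tau_1}$. By (C3), the bound is $O_R(2^{C\tau_1-\alpha\tau_2})$, which is summable in $n$. So almost surely, for each $R$ and all large $n$, the point $s$ lies in no $R$-jump for any $(b_n,v)$ with $v\in\Sigma_\infty$.

It follows that, for fixed $\eta>0$ and large $n$,
$$\delta_n(j_i^-)\ge\eta\quad\Longrightarrow\quad\delta_n(j_i^+)\ge\eta/2.\tag{6}$$
Otherwise some $b_n\theta_nv$ has supremum less than $\eta/2$ on $Q_{j_i^+}(s)$ and at least $\eta$ on $Q_{j_i^-}(s)$. Take the smallest $Q_j(s)$ in the range on which its oscillation is at least $\eta/2$. By (P3), this is an $R$-jump with $R$ depending only on $\eta$.

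*Between ranges.* Choose $\eta_1,\dots,\eta_{m-1}$ successively. By (C2), if $\eta_i$ is small enough, the set
$$A_{n,i}=\{s:\delta_n(j_i^+)\ge\eta_{i-1}/2,\ \ \delta_n(j_{i+1}^-)<\eta_i\}$$
has relative measure at most $\zeta/m$ in every interval of level $j_i^+$. This set is a union of intervals of level $j_{i+1}^-$.

Apply Lemma 11 to its indicator minus the conditional mean of that indicator. Almost surely, $\{n:s\in A_{n,i}\}$ has upper density at most $\zeta/m$.

For all large $n$ outside these sets, (6) and induction give $\delta_n(j_m^+)\ge\eta_{m-1}/2$. By (4), $\delta(b_n\theta_n(s))\ge\eta_{m-1}/4$. ∎

Finally, apply Lemma 12 with $b=1$, $\tau=\tau_1$ and $\Sigma=\Gamma p_H$. For fixed $H,R,\eta$, the supremum is finite by (U1) and (C1). Also $\sum_n2^{-\alpha\tau_1}<\infty$. Hence almost every $s\in K$ has the following property.

> **(NJ)** For all $H,R,\eta,i$ and all sufficiently large $n$ with $\delta(D_{n,i}^{\tau_1}\theta_n(s))\ge\eta$, the point $s$ lies in no $R$-jump for $(1,v)$ in range $i$ with $v\in\Gamma p_H$.

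## 6. Proof of Theorem 1

Let $F_n(j)$ be the mean of $f(\theta_n(\cdot)\Gamma)$ on $Q_j(s)$. By (3) and (4), $f(a_{t_n}\varphi(s)x)=F_n(j_m^+)+o(1)$. Moreover,
$$F_n(j_m^+)=F_n(j_1^-)+\sum_{i=1}^m\big[F_n(j_i^+)-F_n(j_i^-)\big]+\sum_{i=1}^{m-1}\big[F_n(j_{i+1}^-)-F_n(j_i^+)\big].$$
By Lemma 11, the Cesàro averages of the last sum tend to zero almost surely.

Fix a typical $s\in K$ and $\zeta>0$. By Proposition 13, there are $\eta>0$ and a set $\mathcal N$ of lower density at least $1-\zeta$ such that, for $n\in\mathcal N$,
$$\delta(\theta_n(s))\ge\eta,\qquad\delta(D_{n,i}^{\tau_1}\theta_n(s))\ge\eta\quad(1\le i\le m).\tag{7}$$
Since $f$ is bounded and $\zeta$ is arbitrary, it suffices to prove that along $\mathcal N$,
$$F_n(j_i^+)-F_n(j_i^-)\to0,\qquad F_n(j_1^-)\to\int f\,d\mu_L.\tag{8}$$

We may pass to subsequences freely. By (7), choose $\gamma_n\in\Gamma$ so that $\Theta_n=\theta_n\gamma_n$ satisfies $\Theta_n(s)\to g$.

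**Claim.** *Let $Q_n\ni s$ be dyadic intervals with levels in range $i$, and let $q\in\{p_H,q_H\}$. Then $\operatorname{osc}_{Q_n}(\Theta_nq)$ has no accumulation point in $(0,\infty)$.*

For $q=p_H$, this follows from (NJ), because $\Theta_n(s)p_H$ is bounded.

Suppose that $\operatorname{osc}_{Q_n}(\Theta_nq_H)$ has a finite positive limit along a subsequence. Then $\Theta_nv$ is bounded on $Q_n$ for each $v\in V_H$. By the first case, $\Theta_np_H\to gp_H$ uniformly. Along a further subsequence, there are $v\in V_H$ and $s_n\in Q_n$ with
$$\Theta_n(s_n)v-\Theta_n(s)v\to gz\ne0.$$
Lemma 7 shows that $z\in V_H$, since $N_H^\circ$ preserves $V_H$.

Put $D_n=D_{n,i}^{\tau_1}$. Lemma 10(a) and (P2) give
$$D_n\big(\Theta_n(s_n)v-\Theta_n(s)v\big)\to0.$$
Lemma 10(b) gives
$$D_n\big(\Theta_n(s_n)v-\Theta_n(s)(v+z)\big)\to0.$$
Thus $g_n=D_n\Theta_n(s)$ satisfies $g_nz\to0$.

On the other hand, $g_nq_H$ is bounded by Lemma 10(a). By (7), $g_n=k_n\gamma_n'$ with $k_n$ bounded and $\gamma_n'\in\Gamma$. By (U1), $\gamma_n'p_H$ is constant along a subsequence.

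The algebraic stabilizer of $p_H$ has finitely many components. So, along a further subsequence, $g_n=k_n'h_n$, where $k_n'$ is bounded and $h_n$ maps into $\mathbf S_H$. The restrictions $h_n|_{V_H}$ are bounded and have determinant $1$. Their inverses are therefore bounded, which contradicts $g_nz\to0$. This proves the claim.

**The first limit in (8).** Pass to a diagonal subsequence. By the claim, we may assume that every oscillation in Proposition 8 tends to $0$ or $\infty$, at both levels $j_i^-$ and $j_i^+$.

For each $q$, the two limits agree. Otherwise (P3) would give intermediate levels with oscillation in $[1,C]$, contrary to the claim. Proposition 8 therefore gives the same limit measure at both levels.

**The second limit in (8).** Let $Q_n=Q_{j_1^-}(s)$, and let $g\mu_M$ be the limit given by Proposition 8. Then $\theta_n\gamma_nq_M$ is bounded on $Q_n$.

By (5), $\gamma_np_M$ is bounded and its $V'$-component tends to zero. By (U1), it is $G$-fixed for large $n$. Thus $\gamma_n^{-1}G\gamma_n\subset N_M^\circ$. In particular, $U_n=\gamma_nV_M$ is $G$-invariant and equals $\Theta_n(s)V_M$. The boundedness of $\Theta_nq_M$ gives
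$$\|\theta_n(\cdot)\theta_n(s)^{-1}y\|_{Q_n}\ll\|y\|\qquad(y\in U_n).$$

Suppose $G$ acts nontrivially on $U_n$. Then $U_n\cap V'$ contains an eigenvector $y$ of nonpositive weight. The vector $v=\theta_n(s)^{-1}y$ lies in $V'$ and satisfies $\|v\|\gg\|y\|$. For large $n$ this contradicts (5).

Hence $\gamma_n^{-1}G\gamma_n$ fixes $q_M$, and so it lies in $M$. The closed set $\gamma_nM\Gamma/\Gamma$ then contains the dense orbit $Gx$. Thus $M=L$. This proves (8) and Theorem 1. ∎

## 7. Necessity and examples

Write $V^{\le0}=\ker\pi_+$. In this section $V$ is a nontrivial irreducible representation of $G$.

**Proof of Theorem 2.** By analyticity, there are such a $V$ and $v\ne0$ with $\varphi(\Omega)v\subset V^{\le0}$. Let $L=\mathrm{SL}(V)$, and let $x$ be a unimodular lattice containing $v$.

For each $s$, the vector $a_t\varphi(s)v$ converges to some $v_s$. If $v_s=0$, the trajectory diverges. Otherwise every limit measure is supported on the closed set of lattices containing $v_s$. This set has no nonempty $G$-invariant subset, because $Gv_s$ is connected and is not a point. ∎

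**Proof of Proposition 3.** Part (a) holds because a nonzero analytic function on a connected manifold is nowhere flat.

**(b)** We follow the method of [Y]. Here $G=\mathrm{SL}_{m+m'}(\mathbb R)$ and $a_t=\mathrm{diag}(e^{t/m}I_m,e^{-t/m'}I_{m'})$. Let $E^-$ be the contracted subspace and $P$ its stabilizer. The hypothesis of [SW] excludes two possibilities:

- *A weakly constraining pencil*, written here in dual form: a proper subspace $F\ne0$ with $\dim(F\cap\varphi(s)^{-1}E^-)\ge\frac{m'}{m+m'}\dim F$ for all $s$.
- *A partial flag subvariety*: the curve lies in $PRg$, for some $g\in G$ and a proper reductive subgroup $R\supset(a_t)$.

Suppose $v\ne0$ and $\varphi(s)v\in V^{\le0}$ for all $s$.

Assume first that the algebraic orbit of $v$ is closed. Fix $s_1$, and write $\lim_ta_t\varphi(s_1)v=gv=v_0$. The stabilizer $R$ of $v_0$ is proper and reductive, and contains $(a_t)$.

Points of $Gv$ near $v_0$ have the form $puv_0$, with $p\in P$ and $u\in G^+$. Since $uv_0-v_0$ has only positive weights, such a point lies in $V^{\le0}$ only if $uv_0=v_0$. Hence $\varphi(s)\in PRg$ near $s_1$, and everywhere by analyticity. This is excluded.

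If the orbit is not closed, take a real equivariant polynomial map whose zero set is the boundary of the orbit [K, Lemma 1.1]. The image $v_1$ of $v$ is nonzero and unstable, and $a_t\varphi(s)v_1$ stays bounded as $t\to\infty$.

Kempf's optimal parabolic [K, Theorem 4.2] gives a real flag $(F_i)$ with the following property. For every split maximal torus preserving the flag, the point nearest $0$ in the convex hull of the weights of $v_1$ is a positive combination of the characters $\det F_i$.

Choose a basis adapted to both this flag and $\varphi(s)^{-1}E^-$. Let $a_t'$ be the conjugate of $a_t$ that is diagonal in this basis and contracts $\varphi(s)^{-1}E^-$. All $a_t'$-weights of $v_1$ are nonpositive. So some $\det F_i$ has nonpositive weight, which is the pencil inequality for $F_i$. By analyticity, one $i$ works for all $s$. This is also excluded.

**(c)** We adapt the basic lemma of [Sh2]. Complexify $V$, and suppose $v\ne0$ makes $\pi_+(u(F)v)$ flat at a nondegenerate point.

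The polynomials whose composition with $F$ is flat there form a prime ideal containing no polynomial of degree one. Its zero set $\mathcal Z\subset\mathbb C^m$ is irreducible, lies in no affine hyperplane, and satisfies $u(\mathcal Z)v\subset V^{\le0}$.

Put $h_i=E_{00}-E_{ii}$, $h=\sum h_i$ and $X_y=\sum y_iE_{0i}$. Then $a_t=\exp(t\sum r_ih_i)$. Grade $V$ by the eigenvalues of $h$, and let $b$ be the highest degree occurring in $u(\mathcal Z)v$. After translating $\mathcal Z$ and replacing $v$ accordingly, we have $0\in\mathcal Z$, and the degree $b$ component $v_b$ of $v$ is nonzero.

Let $\xi\ne0$ be a Zariski tangent vector to $\mathcal Z$ at $0$. The degree $b+m+1$ component of $u(y)v$ vanishes on $\mathcal Z$. Differentiating it gives $X_\xi v_b=0$.

Since $\mathcal Z$ is irreducible and spans, it contains a basis $y_1,\dots,y_m$ in which every coordinate of $\xi$ is nonzero. Choose $g$ centralizing $h$ with $g^{-1}X_{y_i}g\in\mathbb C^*E_{0i}$. After reordering the basis, LU decomposition gives $g=g^-g^+$, where $g^-$ preserves $V^{\le0}$ and $g^+-1$ strictly raises $a_t$-weights.

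Every weight $\mu$ of the diagonal torus occurring in $g^{-1}v_b$ satisfies $\mu(h_i)\ge0$. To see this, project $g^{-1}v$ and $g^{-1}u(y_i)v$ to the weight string through $\mu$ for the $i$-th copy of $\mathrm{SL}_2$. Both projections have $h_i$-weights at most $\mu(h_i)$. If this number were negative, each irreducible component of the first projection would be a binary form with two distinct zeros of multiplicity greater than half its degree. The projection would vanish, a contradiction.

Now $g^+g^{-1}v_b=(g^-)^{-1}v_b$ lies in $V^{\le0}$ and has the same lowest $a_t$-weight as $g^{-1}v_b$. So some $\mu$ satisfies $\sum r_i\mu(h_i)\le0$. This forces $\mu=0$ and $b=0$. Every weight of $g^{-1}v_b$ then has $\sum\mu(h_i)=0$, and so is zero.

The equation $X_\xi v_b=0$ now shows that each $E_{0i}$ kills $g^{-1}v_b$. This vector is therefore fixed by all $m$ copies of $\mathrm{SL}_2$, which generate $G$. This contradicts the choice of $V$. ∎
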